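\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\AH}{AH}
\DeclareMathOperator{\QC}{QC}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[The non-local connectivity conjecture]{Maximal cusps, islands and the non-local connectivity conjecture}
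\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Bromberg's conjecture that the deformation space of a compact hyperbolizable 3-manifold with a boundary component of genus at least two is not locally connected. For the closure of Schottky space, and of every Bers slice of complex dimension at least two, local connectivity fails at a dense set of boundary points. For acylindrical manifolds we obtain a complete answer, which depends only on the topological complexity of the components of the boundary.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Throughout, $G\subseteq\PSL_2(\C)$ is a non-elementary, torsion-free, geometrically finite Kleinian group, and $M=G\backslash(\Hyp^3\cup\Omega(G))$ is its Kleinian manifold. The \emph{deformation space} $\AH(G)$ consists of the conjugacy classes of discrete faithful representations $G\to\PSL_2(\C)$ that send parabolics to parabolics, with the algebraic topology. It contains the quasiconformal deformation space $\QC(G)$. The deformations supported over a single component $S$ of $\partial M$ form a subset $\QC(G,S)$. This is a Bers slice if $G$ is quasifuchsian, and it is Schottky space if $G$ is a Schottky group.

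When $M$ is acylindrical, $\AH(G)$ is compact \cite{Thu86}. This compactness underlies Thurston's Bounded Image Theorem for the skinning map. Luo and Zhang \cite{LZ24} showed that, for reflection groups, the size of the skinning image is controlled by the topology of the components of $\partial M$. The present paper is about the shape of the deformation space itself.

The Ending Lamination Theorem \cite{BCM12} classifies the points of $\AH(G)$, but by invariants that need not vary continuously. It leaves open the counterpart of the local connectivity problem for the Mandelbrot set. Bromberg \cite{Bro11} discovered that the space of punctured torus groups is not locally connected, and Magid \cite{Mag12} proved the same for closed surface groups. Bromberg predicted that this is the general situation (see also \cite{Can10,Mag12}).

\begin{conj}\label{conj:main}
Consider a compact orientable hyperbolizable 3-manifold with a boundary component of genus at least two. The space of conjugacy classes of discrete faithful representations of its fundamental group into $\PSL_2(\C)$ is not locally connected.
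\end{conj}

For a surface $S$ of genus $g$ with $p$ punctures, put $\xi(S)=3g-3+p$.

\begin{theorem}\label{thm:main}
Let $S$ be a component of $\partial M$ with $\xi(S)\ge2$. Then no set $X$ with
$$\overline{\QC(G,S)}\subseteq X\subseteq\AH(G)$$
is locally connected. In particular, Conjecture \ref{conj:main} holds.
\end{theorem}

The conjecture is the case in which $G$ has no rank one cusps and $X=\AH(G)$. The surface $S$ is allowed to be compressible. The two classical examples give the following.

\begin{cor}\label{cor:bers}
Let $B$ be a Bers slice of complex dimension at least two. Then $\overline B$ and $\partial B$ fail to be locally connected at a dense set of points of $\partial B$. In particular, the Bers compactification is not a closed ball, and the Bers boundary is not a sphere.

The closure of Schottky space of any genus $g\ge2$ also fails to be locally connected at a dense set of boundary points.
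\end{cor}

In complex dimension one, the closure of a Bers slice is a closed disk by a theorem of Minsky \cite{Min99}. Together with the Bounded Image Theorem, his work shows that Theorem \ref{thm:main} is sharp for acylindrical manifolds.

\begin{theorem}\label{thm:acy}
Suppose that $M$ is acylindrical. Then $\overline{\QC(G)}$ is locally connected if and only if $\xi(S)\le1$ for every component $S$ of $\partial M$. In that case it is homeomorphic to a product of closed disks.
\end{theorem}

For example, let $G$ be the orientation preserving subgroup of the group generated by reflections in a circle packing with polyhedral contact graph. A face with $n$ sides contributes an $n$-punctured sphere to $\partial M$. So $\overline{\QC(G)}$ is locally connected exactly when the topological complexity $\mathcal{C}_{top}$ of \cite{LZ24}, the largest number of sides of a face, is at most $4$. This cannot be seen on the locus of reflection groups, whose closure has a finite cell structure \cite{LLM22}.

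\subsection{Maximal cusps and comb points}
A \emph{maximal cusp} for $S$ is a geometrically finite group obtained from $G$ by pinching a pants decomposition of $S$ (Definition \ref{defn:cusp}). Near any maximal cusp we will find points of the following kind.

\begin{defn}
A point $\sigma\in\overline{\QC(G,S)}$ is a \emph{comb point} if there are
\begin{itemize}
\item an open neighborhood $U$ of $\sigma$ in $\AH(G)$;
\item pairwise disjoint sets $U_k\subseteq U$, each open and closed in $U$; and
\item points $\sigma_k\in U_k\cap\QC(G,S)$ with $\sigma_k\to\sigma$.
\end{itemize}
\end{defn}

\begin{theorem}\label{thm:comb}
If $\xi(S)\ge2$, then every maximal cusp for $S$ is a limit of comb points.
\end{theorem}

Every small neighborhood of a comb point meets each of $\QC(G,S)$ and $\QC(G)$ in a set with infinitely many components. Thus these spaces \emph{self-bump}.

\subsection{Islands in twist planes}
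A representation of a surface group can be twisted along a parabolic curve $\gamma$ by any complex amount $z$. We call this family a \emph{twist plane}. An \emph{island} is a bounded open set in the plane which contains a discrete faithful representation, but has no representation with discrete torsion-free image on its boundary.

The heart of the paper is Theorem \ref{thm:island}. It produces islands on the five-punctured sphere and on the twice-punctured torus, with a whole pants decomposition kept parabolic. Since thrice-punctured spheres are rigid, such an island can be transplanted into any deformation space.

\subsection{Proof sketch for Theorem \ref{thm:main}}
If $\rho(\gamma)$ is nearly parabolic, with complex length $2\pi i/\tau$, then $\rho(\gamma)^n=\rho(\gamma)^{n-\tau}$. So the $n$-th Dehn twist of $\rho$ is also its complex twist by $n-\tau$. Dehn twists preserve discreteness. Hence an obstruction to discreteness in the twist plane reappears near $\tau=n$, for every large $n$. An island therefore gives infinitely many separate pieces of $\AH(G)$, accumulating where $\gamma$ is parabolic.

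To find an island we use the same identity once more. In the twist plane of a four-punctured sphere there are obstructions along the real axis and along a row of vertical teeth, and there is a discrete group between two teeth. On a surface with two pants curves $\beta_1,\beta_2$, we twist along both at once, at a suitable real ratio of speeds. The real axis for $\beta_1$ then closes the gap between the teeth for $\beta_2$.

Finally, we imitate this simultaneous twist by a very small twist along a single transverse curve $\gamma$. Where $\tau(\beta_j)$ is close to a large integer $m_j$, it moves with speed proportional to $c_jm_j^3$. Here $c_j$ is the derivative of the squared trace of $\beta_j$. We exhibit a maximal cusp at which $c_1/c_2$ is real and non-zero. The integers $m_1,m_2$, whose signs are free, then give any real ratio we like.

\subsection{Discussion on related works}
\subsubsection{Topology of deformation spaces}
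Bumping was discovered by Anderson and Canary \cite{AC96}, and self-bumping by McMullen \cite{McM98} and Bromberg and Holt \cite{BH01}. These results and the examples of \cite{Bro11,Mag09,Mag12} rest on wrapping the manifold around a cusp, which requires an essential annulus. Our argument uses no wrapping. To our knowledge, no Bers slice and no acylindrical deformation space was known to self-bump or to fail to be locally connected.

In the other direction, suppose that the boundary is incompressible. Then local connectivity holds at points without new parabolics and at quasiconformally rigid points \cite{BBCM11,BBCLM19}. Theorem \ref{thm:comb} shows that it does not hold on a whole neighborhood of a maximal cusp. We do not treat groups with torsion, nor cylindrical manifolds all of whose boundary components have $\xi\le1$.

\subsubsection{Sources of the method}
Two ideas come from \cite{Bro11}. One is to turn a bounded piece of a discreteness locus into a comb by Dehn filling. The other is to obtain such a piece from two copies of the Maskit slice that face each other. What is new here is the way the facing copies are produced, and the fact that the construction does not depend on $M$.

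The relation between high Dehn twists and rank two cusps is developed in \cite{BO88,KT90}. The family in \S\ref{sec:four} is classical \cite{Kra90,KS93}, and the shape of one-dimensional slices near a cusp is studied in \cite{Miy03}. In complex dynamics, Lavaurs \cite{Lav89} used the parallel theory of parabolic implosion to show that the cubic connectedness locus is not locally connected.

\section{Cusps, twists and Dehn filling}\label{sec:fill}
This section sets up complex twists and relates them to Dehn filling. Its main result is Proposition \ref{prop:fill}.

\subsection{Cusps and blocks}
A discrete faithful representation $\rho$ of $\pi_1(N)$ \emph{uniformizes} the oriented 3-manifold $N$ if it is geometrically finite and is induced by an orientation preserving homeomorphism from $N$ to its Kleinian manifold. A \emph{multicurve} is a possibly empty union of disjoint, pairwise non-isotopic, essential, non-peripheral simple closed curves. Deleting a multicurve from $\partial N$ does not change $\pi_1(N)$.

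\begin{defn}\label{defn:cusp}
Let $P$ be a multicurve on $S$. A \emph{cusp of type $P$} is a representation of $G$ that uniformizes $M- P$ by a homeomorphism which is conformal on $\partial M- S$. It is \emph{maximal} if $P$ is a pants decomposition.

Let $\Sigma$ be an oriented surface of finite type, with a pants decomposition $P$ and a multicurve $Q$. A \emph{block from $P$ to $Q$} is a representation of $\pi_1(\Sigma)$ that uniformizes
$$\Sigma\times[0,1]-(P\times\{0\}\cup Q\times\{1\}).$$
\end{defn}

By Thurston's hyperbolization theorem for pared manifolds \cite{Mor84}, a block from $P$ to $Q$ exists whenever $P$ and $Q$ have no isotopy class in common. By Marden's isomorphism theorem \cite{Mar74}, a cusp of empty type belongs to $\QC(G,S)$.

The next lemma is well known (compare \cite{CCHS03}). For Bers slices and acylindrical manifolds any pants decomposition will do.

\begin{lem}\label{lem:exist}
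There is a maximal cusp for $S$.
\end{lem}
\begin{proof}
The identity representation is a cusp of empty type. Let $\rho$ be a cusp of type $P$, and let $S'$ be a component of $S- P$ that is not a pair of pants. It suffices to find a simple closed curve $\alpha\subseteq S'$ such that $\rho(\alpha)$ is loxodromic and generates its centralizer. Indeed, adding $\alpha$ to the parabolic locus then gives a pared manifold. Hyperbolization, followed by a quasiconformal deformation over $\partial M- S$, gives a cusp of type $P\cup\alpha$.

The property we want is invariant under quasiconformal deformation, so we may assume that the convex core has interior. Then $S'$ is realized as an embedded pleated surface in the boundary of the core. It carries a compact minimal lamination $\lambda$ whose leaves are geodesics of the 3-manifold: take a minimal component of the bending lamination, or any simple closed geodesic if there is no bending.

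Let $\alpha$ be a simple closed geodesic of $S'$ that is Hausdorff close to $\lambda$, and let $\widetilde\alpha\subseteq\Hyp^3$ be a component of its preimage. Long subarcs of $\widetilde\alpha$ are close to geodesic segments. Hence $\rho(\alpha)$ is loxodromic, and $\widetilde\alpha$ is as close as we like to its axis. If $g\in\rho(G)$ commutes with $\rho(\alpha)$, then $g\widetilde\alpha$ is close to $\widetilde\alpha$ in $\Hyp^3$. As $S'$ is embedded and $\lambda$ is compact, it is also close in the path metric on the boundary of the convex hull. In that surface, a neighborhood of $\widetilde\alpha$ of definite width is a strip, and contains only one complete geodesic. So $g\widetilde\alpha=\widetilde\alpha$, and $g$ is a power of $\rho(\alpha)$.
\end{proof}

Let $\K\subseteq\Hom(\pi_1(\Sigma),\PSL_2(\C))$ be the set of representations whose image is discrete, torsion-free and non-elementary. They need not be faithful. The set $\K$ is invariant under conjugation and under automorphisms of $\pi_1(\Sigma)$.

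\begin{lem}\label{lem:closed}
The set $\K$ is closed.
\end{lem}
\begin{proof}
Let $\rho_k\in\K$ converge to $\rho$. By the theorem of J{\o}rgensen and Klein \cite{JK82}, the image of $\rho$ is discrete and non-elementary, and $\ker\rho\subseteq\ker\rho_k$ for large $k$. If $\rho(g)$ has finite order, then so does $\rho_k(g)$ for large $k$. Thus $\rho_k(g)=1$, and so $\rho(g)=1$.
\end{proof}

\subsection{Complex twists}
Call $g\in\PSL_2(\C)$ \emph{nearly parabolic} if $g\ne1$ and $|\tr^2g-4|<1$. Let $\log g$ be the principal logarithm of the lift of $g$ whose trace has positive real part. Put $g^t=\exp(t\log g)$ for $t\in\C$. This is holomorphic in $(g,t)$.

A \emph{period} of $g$ is a number $\tau$ such that $\log g$ has eigenvalues $\pm\pi i/\tau$. If $g$ is not parabolic it has two periods $\pm\tau$, and $g^t=1$ exactly when $t\in\tau\Z$. For $|\tau|\ge10$,
\begin{equation}\label{eq:period}
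\tau\text{ is a period of }g\iff \tr^2g-4=f(\tau),\qquad f(\tau)\coloneqq-4\sin^2(\pi/\tau).
\end{equation}
Note that $f'(\tau)=8\pi^2\tau^{-3}(1+O(\tau^{-2}))$ as $\tau\to\infty$.

Let $P=\gamma_1\cup\dots\cup\gamma_k$ be a multicurve on $\Sigma$, and let $\rho$ be a representation of $\pi_1(\Sigma)$ with every $\rho(\gamma_j)$ nearly parabolic. Suppose that a based loop $\alpha$ crosses $\gamma_{j_1},\dots,\gamma_{j_r}$ in this order. Let $g_l$ be the loop that follows $\alpha$ to the $l$-th crossing, turns left, goes once around $\gamma_{j_l}$, and returns along $\alpha$. For $t\in\C^k$, the usual bending formula
\begin{equation}\label{eq:twist}
(T_P^t\rho)(\alpha)=\rho(g_1)^{t_{j_1}}\cdots\rho(g_r)^{t_{j_r}}\rho(\alpha)
\end{equation}
defines a representation $T^t_P\rho$. It is continuous in $(\rho,t)$ and holomorphic in $t$, and $T_P^sT_P^t=T_P^{s+t}$.

For $n\in\Z^k$ we have $T_P^n\rho=\rho\circ D_P^n$, where $D_P^n$ is the product of the $n_j$-th powers of the left Dehn twists about the $\gamma_j$. Consequently, if $\tau_j$ is a period of $\rho(\gamma_j)$ for each $j$, then
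\begin{equation}\label{eq:key}
\rho\circ D_P^n=T_P^{\,n-\tau}\rho,\qquad\text{and so}\qquad \rho\in\K\iff T_P^{\,n-\tau}\rho\in\K.
\end{equation}

\subsection{Attaching a block and filling}
We use the hyperbolic Dehn filling theorem in the following form. It is due to Thurston in finite volume, and was extended in \cite{BO88,Com96}. The version below, which allows rank one cusps and keeps the conformal boundary fixed, is the qualitative content of the filling theorem of \cite{FPS22}.

\begin{theorem}\label{thm:dehn}
Let $\widehat\Gamma$ be a torsion-free geometrically finite Kleinian group, and fix some of its rank two cusps. Fill these cusps along sufficiently long slopes. The result is the Kleinian manifold of a geometrically finite group $\Gamma$ with the same conformal boundary. After normalization, as all the slopes tend to infinity, the natural surjections $\widehat\Gamma\to\Gamma$ converge to the identity, and $\Gamma$ converges geometrically to $\widehat\Gamma$.
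\end{theorem}

If $\Sigma$ is a component of $\partial N$, we write $\rho|_\Sigma$ for the composition of $\rho$ with $\pi_1(\Sigma)\to\pi_1(N)$. For $n\in\Z^k$, the notation $n\to\infty$ means $\min_j|n_j|\to\infty$, with no restriction on signs.

\begin{prop}\label{prop:fill}
Let $\Sigma$ be a component of $\partial N$, with a pants decomposition $P=\gamma_1\cup\dots\cup\gamma_k$. Suppose that $\rho$ uniformizes $N- P$, and let $\eta$ be a block from $P$ to $Q$. Then there are $t^*\in\C^k$ and, for all $n\in\Z^k$ with $\min_j|n_j|$ large, representations $\rho_n$ of $\pi_1(N)$ such that:
\begin{enumerate}
\item $T_P^{t^*}(\rho|_\Sigma)$ is conjugate to $\eta$;
\item $\rho_n$ uniformizes $N- D_P^n(Q)$, with the same conformal structure as $\rho$ on $\partial N-\Sigma$;
\item $\rho_n\to\rho$ as $n\to\infty$;
\item $\rho_n(\gamma_j)$ has a period $\tau_j(n)$ with $n_j-\tau_j(n)\to t_j^*$ as $n\to\infty$.
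\end{enumerate}
\end{prop}
\begin{proof}
In the manifold of $\rho$, each component of $\Sigma- P$ faces a totally geodesic thrice-punctured sphere. The same holds at the bottom of the block. Cut off the ends beyond these surfaces, and glue corresponding surfaces by the isometries that respect the markings. (If $\rho$ is itself a thrice-punctured sphere group, this glues two boundary surfaces of the block to each other.) The horospherical annuli on which $\gamma_j$ has a given small length match up, so the result is complete. Its convex core has finite volume. We obtain a geometrically finite group $\widehat\Gamma$ with Kleinian manifold
$$\widehat N=\bigl(N\cup_{\Sigma}\Sigma\times[0,1]\bigr)-(P\times\{0\}\cup Q\times\{1\}).$$
Its holonomy restricts to $\rho$ on $\pi_1(N)$, and to a conjugate of $\eta$ on the upper copy of $\Sigma$. The ends facing $\partial N-\Sigma$ have not changed.

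Each $\gamma_j$ now lies in a rank two cusp, whose group is generated by $\gamma_j$ and a meridian $\omega_j$. The holonomy of $\omega_j$ is $\rho(\gamma_j)^{t_j^*}$ for some $t_j^*\notin\R$. Pushing a loop from below $P\times\{0\}$ to above it inserts a meridian at each crossing. For suitable orientations of the $\omega_j$, this is formula \eqref{eq:twist} with $t=t^*$. This proves (1).

Fill the cusps so as to kill $\omega_j\gamma_j^{-n_j}$. By twisting along the annuli $\gamma_j\times[0,1]$, the filled manifold is identified with $N- D_P^n(Q)$, compatibly with the inclusion of the lower part. Let $\widehat\rho_n$ be the representation of $\pi_1(\widehat N)$ given by Theorem \ref{thm:dehn}, and let $\rho_n$ be its restriction to $\pi_1(N)$. Then (2) and (3) hold.

The commuting elements $\widehat\rho_n(\omega_j)$ and $\rho_n(\gamma_j)$ converge to parabolics, so their logarithms are proportional. Thus $\widehat\rho_n(\omega_j)=\rho_n(\gamma_j)^{t_j(n)}$ with $t_j(n)\to t_j^*$. The filling relation gives $\rho_n(\gamma_j)^{n_j-t_j(n)}=1$, and the exponent is not real. So
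$$n_j-t_j(n)=q\tau$$
for a period $\tau$ of $\rho_n(\gamma_j)$ and an integer $q\ge1$.

Suppose that $q\ge2$ along a sequence $n\to\infty$. Put $l=\lfloor q/2\rfloor$, and choose $p\in\Z$ with $\re(p-l\tau)\in[0,1]$. We have $\im(p-l\tau)=(l/q)\im t_j(n)$, where $l/q\in[\frac13,\frac12]$. Hence a subsequence of
$$\rho_n(\gamma_j)^p=\rho_n(\gamma_j)^{p-l\tau}$$
converges to $\rho(\gamma_j)^{t'}$ with $t'\notin\Z+t_j^*\Z$. By geometric convergence this element lies in $\widehat\Gamma$. That contradicts the description of the cusp group. So $q=1$ eventually, which proves (4).
\end{proof}

\begin{cor}\label{cor:approx}
Let $\rho$ be a maximal cusp for $S$. Then $\rho\in\overline{\QC(G,S)}$. Moreover, $\rho$ is a limit of maximal cusps whose types lie in any prescribed mapping class group orbit of pants decompositions.
\end{cor}
\begin{proof}
Let $P$ be the type of $\rho$, and apply Proposition \ref{prop:fill} with $N=M$ and $\Sigma=S$. For the first claim take $Q=\emptyset$. For the second, take $Q$ in the prescribed orbit with no curve in common with $P$. Such a $Q$ is obtained by applying a high power of a pseudo-Anosov map.
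\end{proof}

\section{The twist plane of a four-punctured sphere}\label{sec:four}
Here we find explicit obstructions to discreteness in the simplest twist plane, and a cusp that lies between them.

\subsection{Normal form}
For a non-zero column vector $w=(w_1,w_2)$, and for $x\in\C$, put
$$A(w)=I+2\begin{pmatrix}w_1w_2&-w_1^2\\ w_2^2&-w_1w_2\end{pmatrix},\qquad L_x=\begin{pmatrix}1&x\\0&1\end{pmatrix}.$$
Every parabolic has the form $A(w)$, where $w$ is unique up to sign, and its fixed point is $w_1/w_2$. We have $gA(w)g^{-1}=A(gw)$ for $g\in\SL_2(\C)$, and
\begin{equation}\label{eq:trace}
\tr\bigl(A(v)A(w)^{\pm1}\bigr)=2\mp4\det(v,w)^2.
\end{equation}
Write $v_x=(x,1)$ and $A_x=A(v_x)$. Then $A_{x+1}A_x=L_2$ in $\PSL_2(\C)$. The elements $A_0,A_1$ generate the congruence group $\Gamma(2)$, which contains $A_k$ for all $k\in\Z$.

Let $W$ be a four-holed sphere, with $\pi_1(W)=\langle a,b,c,d\mid abcd=1\rangle$. For $\mu\in\C$ define a representation $\phi_\mu$ by
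$$\phi_\mu(a)=A_1,\qquad\phi_\mu(b)=A_0,\qquad\phi_\mu(c)=A_\mu^{-1},\qquad\phi_\mu(d)=A_{\mu+1}^{-1}.$$
Twisting by $t$ along the curve $ab$ conjugates $\langle c,d\rangle$ by $L_{\pm2t}$. So it replaces $\mu$ by $\mu\pm2t$, where the sign depends only on the orientation.

\begin{lem}\label{lem:normal}
A faithful representation of $\pi_1(W)$ in which $a,b,c,d$ and $ab$ are parabolic is conjugate to $\phi_\mu$ for some $\mu\notin\Z$.
\end{lem}
\begin{proof}
Normalize so that $ab$ maps to $L_2$. Neither $b$ nor $c$ commutes with $ab$, so their images do not fix $\infty$. We may assume that they fix $0$ and $\mu$. If $g$ is a parabolic fixing $x\in\C$ and $L_2g^{-1}$ is parabolic, a trace computation gives $g=A_x$. Apply this to $a=(ab)b^{-1}$ and to $d^{-1}=(ab)c$. Finally, if $\mu\in\Z$, then $\langle a,b\rangle$ and $\langle c,d\rangle$ have the same image.
\end{proof}

\subsection{The teeth and the gap}
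Define
$$F=\Bigl(\R\ \cup\ \bigcup_{k\in\Z}\{k+ir:-1<r<1\}\ \cup\ \bigcup_{k\in\Z}\{\mu:|\mu-k|<\tfrac12\}\Bigr)-\Z.$$
Note that $F=-F$.

\begin{lem}\label{lem:teeth}
If $\mu\in F$, then the image of $\phi_\mu$ is not contained in any discrete torsion-free group.
\end{lem}
\begin{proof}
Suppose that the image is discrete and torsion-free.

If $\mu\in\R$, the image is a Fuchsian group containing $\Gamma(2)$. The surface $\Hyp^2/\Gamma(2)$ has Euler characteristic $-1$, so it covers no other surface. Hence $A_\mu\in\Gamma(2)$. Its entry $1+2\mu$ is then an odd integer, so $\mu\in\Z$.

If $\mu=k+ir$ with $0<|r|<1$, then $A_kA_\mu^{-1}$ has trace $2-4r^2$ and is elliptic.

If $0<|\mu-k|<\frac12$, then the parabolics $A_k$ and $A_\mu$ satisfy
$$0<|\tr[A_k,A_\mu]-2|=16|\mu-k|^4<1.$$
This violates J{\o}rgensen's inequality.
\end{proof}

Let $\delta=a(bc)b(bc)^{-1}$. This is the image of $ab$ under a Dehn twist about $bc$. So it is a simple closed curve in $W$ that crosses $ab$.

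\begin{lem}\label{lem:gap}
If $\mu\notin\Z$ and $\phi_\mu(\delta)$ is parabolic, then $\re\mu=-\frac12$ and $0<|\im\mu|<1$.
\end{lem}
\begin{proof}
We have $\phi_\mu(\delta)=A_1A(w)$, where
$$w=A_0A_\mu^{-1}v_0=(2\mu^2,\ 4\mu^2+2\mu+1).$$
By \eqref{eq:trace}, its trace is $2-4(2\mu^2+2\mu+1)^2$. Hence $2\mu^2+2\mu+1\in\{0,1,-1\}$. The non-integral solutions are $(-1\pm i)/2$ and $(-1\pm i\sqrt3)/2$.
\end{proof}

There is a simple picture behind these lemmas. The isometric circles of the two pants groups include two horizontal rows of tangent circles of diameter $1$, offset by $\mu$. When the rows are aligned, they touch at height $1$. When they are staggered, one row sinks into the gaps of the other, down to height $\sqrt3/2$.

\section{Islands in twist planes}\label{sec:island}
We now pass to surfaces with $\xi=2$. The goal is Theorem \ref{thm:island}.

\subsection{The two models}
Starting from $W$, form a punctured surface $\Sigma$ in one of two ways.
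\begin{itemize}
\item[(I)] Attach a pair of pants along $c$. Then $\Sigma$ is a five-punctured sphere. Write $c=yy'$, where $y,y'$ are the two new peripheral generators.
\item[(II)] Glue $a$ to $c$. Then $\Sigma$ is a twice-punctured torus, and $\pi_1(\Sigma)$ has an extra generator $e$ with $eae^{-1}=c^{-1}$. Put $y=ede^{-1}$ and $y'=e(ad)^{-1}e^{-1}$, so that again $c=yy'$.
\end{itemize}
In both cases $y$ is peripheral in $\Sigma$. Define
$$\gamma_1=ab,\quad\gamma_2=c,\qquad\beta_1=bc,\quad\beta_2=by,$$
and put $P=\gamma_1\cup\gamma_2$ and $Q=\beta_1\cup\beta_2$. We call $(\Sigma,P)$ a \emph{model}.

Cutting $\Sigma$ along $\beta_1$ leaves a four-holed sphere $W'$, together with a pair of pants in case (I). The surface $W'$ has standard generators $b,y,y',(byy')^{-1}$, and $\beta_2$ is a simple closed curve in it. So $P$ and $Q$ are pants decompositions. They share no curve, since $\beta_j$ crosses $\gamma_j$.

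\begin{theorem}\label{thm:island}
For each model $(\Sigma,P)$ there are a block $\zeta$ from $P$ to a pants decomposition, and a bounded open set $O\subseteq\C$ containing $0$, such that
$$T_P^{(z,0)}\zeta\notin\K\qquad\text{for all }z\in\partial O.$$
\end{theorem}

The proof has two ingredients. The first is an island for a simultaneous twist along both curves of $Q$.

\begin{prop}\label{prop:oblique}
There are a block $\theta$ from $Q$ to a pants decomposition $R$, a real number $\kappa\ne0$, and a bounded open set $O'\subseteq\C$ containing $0$, such that
$$T_Q^{(\kappa s,s)}\theta\notin\K\qquad\text{for all }s\in\partial O'.$$
\end{prop}

The second describes the effect on $Q$ of a twist along $\gamma_1$. Put
$$u_j(\rho,z)=\tr^2\bigl((T_P^{(z,0)}\rho)(\beta_j)\bigr)-4.$$

\begin{prop}\label{prop:real}
Let $\eta$ be a block from $P$ to $Q$, and let $c_j=\partial_zu_j(\eta,0)$. Then $c_1$ and $c_2$ are non-zero, and $c_1/c_2$ is real.
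\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:island} assuming Propositions \ref{prop:oblique} and \ref{prop:real}]
Let $\eta$ be a block from $P$ to $Q$. Apply Proposition \ref{prop:fill} to $N=\Sigma\times[0,1]- P\times\{0\}$, its boundary component $\Sigma\times\{1\}$ with pants decomposition $Q$, the representation $\eta$, and the block $\theta$. We obtain $t^*\in\C^2$, blocks $\eta_m$ from $P$ to $D_Q^m(R)$, and periods $\tau_j(m)$ of $\eta_m(\beta_j)$. The representation $T_Q^{t^*}\eta$ is conjugate to $\theta$, and
$$\eta_m\to\eta,\qquad m_j-\tau_j(m)\to t_j^*\qquad\text{as }m\to\infty.$$

Since $\kappa c_2/c_1$ is real and non-zero, we can let $m\to\infty$ along a sequence in $\Z^2$ with
$$\frac{c_1m_1^3}{c_2m_2^3}\longrightarrow\kappa.$$
Put $\varepsilon_m=-8\pi^2/(c_2m_2^3)$ and $(\kappa_1,\kappa_2)=(\kappa,1)$, and consider
$$\eta_{m,s}=T_P^{(\varepsilon_ms,\,0)}\eta_m,\qquad s\in\overline{O'}.$$
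All limits below are uniform in $s$. Clearly $\eta_{m,s}\to\eta$.

The holomorphic functions $u_j(\eta_m,\cdot)$ converge locally uniformly to $u_j(\eta,\cdot)$, and $u_j(\eta_m,0)=f(\tau_j(m))$. By Taylor's formula,
$$\frac{m_j^3}{8\pi^2}\Bigl(u_j(\eta_m,\varepsilon_ms)-f(\tau_j(m))\Bigr)\longrightarrow-\kappa_js.$$
On the other hand, $\tau_j(m)=m_j+O(1)$. So the functions
$$x\longmapsto\frac{m_j^3}{8\pi^2}\Bigl(f(\tau_j(m)+x)-f(\tau_j(m))\Bigr)$$
converge locally uniformly on $\C$ to the identity. By Rouch\'e's theorem and \eqref{eq:period}, the element $\eta_{m,s}(\beta_j)$ has a period
$$\tau_j(m,s)=\tau_j(m)-\kappa_js+o(1).$$
Now \eqref{eq:key} gives
$$\eta_{m,s}\circ D_Q^m=T_Q^{\,m-\tau(m,s)}\eta_{m,s}\longrightarrow T_Q^{\,t^*+(\kappa s,s)}\eta.$$
The limit is conjugate to $T_Q^{(\kappa s,s)}\theta$. For $s\in\partial O'$, these limits form a compact set disjoint from the closed set $\K$. So for some $m$ in our sequence, $\eta_{m,s}\notin\K$ for all $s\in\partial O'$. Take $\zeta=\eta_m$ and $O=\varepsilon_mO'$.
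\end{proof}

\subsection{Closing the gap}
\begin{proof}[Proof of Proposition \ref{prop:oblique}]
Identify $W'$ with $W$ by its standard generators, so that $\beta_2$ corresponds to $ab$. Let $\delta\subseteq W'$ be the curve of Lemma \ref{lem:gap}. There are infinitely many ways to extend $\delta$ to a pants decomposition $R$ of $\Sigma$. Choose one that does not contain $\beta_1$. It does not contain $\beta_2$ either, because $\delta$ crosses $\beta_2$. Let $\theta$ be a block from $Q$ to $R$.

Fix a lift of $\beta_j$ to the universal cover of $\Sigma$. The stabilizers of the two adjacent lifted pairs of pants generate a subgroup $H_j\cong\pi_1(W)$, in which $\beta_j$ corresponds to $ab$. We take $H_2=\pi_1(W')$. By Lemma \ref{lem:normal}, $\theta|_{H_j}$ is conjugate to $\phi_{\mu_j}$ with $\mu_j\notin\Z$. By \eqref{eq:twist}, the restriction of $T_Q^t\theta$ to $H_j$ is conjugate to $\phi_{\mu_j\pm2t_j}$. Replace $\mu_j$ by $-\mu_j$ if the sign is negative. Since $F=-F$, Lemma \ref{lem:teeth} gives
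\begin{equation}\label{eq:forbid}
\mu_1+2t_1\in F\ \text{ or }\ \mu_2+2t_2\in F\quad\Longrightarrow\quad T_Q^t\theta\notin\K.
\end{equation}
As $\theta\in\K$, we have $\im\mu_1\ne0$. By Lemma \ref{lem:gap}, $\mu_2=k+\frac12+ir$ with $k\in\Z$ and $0<|r|<1$.

Choose $r'$ of the same sign as $r$ with $|r|<|r'|<1$, and put
$$\kappa=-\frac{\im\mu_1}{r'-r}.$$
On the line $t=(\kappa s,s)$, use the coordinate $x=\mu_2+2s$. The two numbers in \eqref{eq:forbid} become $\mu_1+\kappa(x-\mu_2)$ and $x$. The first is real exactly when $\im x=r'$.

Consider the open rectangle with corners $k$, $k+1$, $k+1+ir'$ and $k+ir'$. It contains $x=\mu_2$. On the two vertical sides and on the real side, $x\in F$ except at $k$ and $k+1$. On the fourth side, $\mu_1+\kappa(x-\mu_2)\in F$ except at the finitely many points where this number is an integer. Each exceptional point has a punctured neighborhood on which one of the two numbers lies in $F$. Remove from the rectangle small closed disks about the exceptional points, and let $O'$ be the corresponding set in the $s$-plane. Then $0\in O'$, and \eqref{eq:forbid} applies at every point of $\partial O'$.
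\end{proof}

\subsection{The ratio of the speeds}
\begin{proof}[Proof of Proposition \ref{prop:real}]
By Lemma \ref{lem:normal} we may assume that $\eta$ restricts to $\phi_\mu$ on $\pi_1(W)$, with $\mu\ne0$. Write $\eta(y)=A(w)^{-1}$. The element $y$ commutes with neither $b$ nor $ab$, so $w_1\ne0$ and $w_2\ne0$. By \eqref{eq:trace},
\begin{equation}\label{eq:beta}
\tr\eta(\beta_1)=2+4\mu^2,\qquad\tr\eta(\beta_2)=2+4w_1^2.
\end{equation}
Both elements are parabolic, so $\mu,w_1\in\{i,-i\}$.

Now twist along $\gamma_1$, and write $s=\pm2z$. Up to conjugacy, the images of $a,b$ stay fixed, and those of $c,d$ are conjugated by $L_s$. In case (I) the image of $y$ is also conjugated by $L_s$. In case (II) the image of $e$ is multiplied on the left by $L_s$. So \eqref{eq:beta} continues to hold, with $\mu+s$ in place of $\mu$ and a vector $w(s)$ in place of $w$. The derivatives of the squared traces at $s=0$ are
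$$-32\mu\qquad\text{and}\qquad-32\,w_1w_1'(0).$$
It remains to show that $w_1'(0)$ is real and non-zero.

In case (I), $w(s)=L_sw$, so $w_1'(0)=w_2\ne0$. The element $\eta(y')=A(w)A_\mu^{-1}$ is parabolic and has trace $2+4(w_1-\mu w_2)^2$. Hence $w_1-\mu w_2\in\{0,i,-i\}$, and $w_2$ is real.

In case (II), $\eta(e)$ conjugates $A_1$ to $A_\mu$. So it has a lift $E\in\SL_2(\C)$ with $Ev_1=v_\mu$. Let $(p,q)$ be the first column of $E$. Then $p-\mu q=1$, and we may take
$$w=Ev_{\mu+1}=v_\mu+\mu(p,q)=(\mu(1+p),\ p).$$
Thus $p=w_2\ne0$, and $p=w_1/\mu-1$ is real. After twisting,
$$w(s)=L_sEv_{\mu+s+1}=L_s\bigl(w+s(p,q)\bigr).$$
So $w_1'(0)=w_2+p=2p$, which is real and non-zero.
\end{proof}

\section{The local topology of deformation spaces}
We first derive Theorem \ref{thm:main} and Corollary \ref{cor:bers} from Theorem \ref{thm:comb}. We then prove that theorem, and finish with the acylindrical case.

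\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:comb}]
By Lemma \ref{lem:exist}, there is a comb point $\sigma$. Suppose that $\sigma$ has a connected neighborhood in $X$ that is contained in $U$. For all large $k$ this neighborhood contains $\sigma_k$, so it lies in $U_k$. This is impossible, since the $U_k$ are disjoint.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bers} assuming Theorem \ref{thm:comb}]
Maximal cusps are dense in the boundary of a Bers slice \cite{McM91} and in the boundary of Schottky space \cite{CCHS03}. So comb points are dense there too, and the closure is not locally connected at any of them.

It remains to treat $\partial B$. Realize $B$ as a bounded domain in $\C^{\xi(S)}$ by the Bers embedding \cite{Ber70}, and let $\sigma$ be a comb point. Let $\sigma_k'$ be the first point of $\partial B$ on the segment from $\sigma_k$ to $\sigma$. For large $k$, the segment from $\sigma_k$ to $\sigma_k'$ lies in $U$, so $\sigma_k'\in U_k$. As $\sigma_k'\to\sigma$, the previous argument applies to $\partial B$.
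\end{proof}

\subsection{From islands to comb points}
\begin{proof}[Proof of Theorem \ref{thm:comb}]
Since $\xi(S)\ge2$, there is a pants decomposition $P'\cup P$ of $S$ such that a component $\Sigma$ of $S- P'$ forms a model with $P$. Use model (I) if $S$ has genus zero, and model (II) otherwise. By Corollary \ref{cor:approx}, it suffices to find comb points arbitrarily close to a maximal cusp $\rho_*$ whose type has this form.

Let $\zeta$ and $O$ be given by Theorem \ref{thm:island}. Apply Proposition \ref{prop:fill} to $N=M- P'$, the representation $\rho_*$, and the block $\zeta$. This gives $t^*\in\C^2$, representations $\rho_n$ and periods $\tau_j(n)$. The $\rho_n$ are maximal cusps for $S$, so they lie in $\overline{\QC(G,S)}$.

\medskip\noindent\textbf{Step 1} (Separating sets).
For $z\in\partial O$ we have $T_P^{t^*+(z,0)}(\rho_*|_\Sigma)\notin\K$. The set $\K$ is closed and $\partial O$ is compact. So there are $\varepsilon>0$ and an open neighborhood $\mathcal N$ of $\rho_*$ in $\Hom(G,\PSL_2(\C))$ such that
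\begin{equation}\label{eq:wall}
T_P^{\,t^*+(z,z')}(\rho|_\Sigma)\notin\K\qquad\text{for }\rho\in\mathcal N,\ z\in\partial O,\ |z'|<\varepsilon.
\end{equation}
We may take $\mathcal N$ to be invariant under conjugation. Let $\mathcal N_0\subseteq\mathcal N$ be any compact neighborhood of $\rho_*$. Fix an integer $l$ so large that $n_1,n_2\ge l$ implies
\begin{equation}\label{eq:inside}
\rho_n\in\mathcal N_0,\qquad n_1-\tau_1(n)-t_1^*\in O,\qquad|n_2-\tau_2(n)-t_2^*|\le\varepsilon/2,
\end{equation}
and so large that all arguments of $f$ below have modulus at least $10$.

Write $h_j(\rho)=\tr^2\rho(\gamma_j)-4$. Define open subsets of $\C$ by
$$V=\{f(l-t_2^*-z'):|z'|<\varepsilon\},\qquad O_k=\{f(k-t_1^*-z):z\in O\}\quad(k\ge l),$$
and open subsets of $\AH(G)$ by
$$U=\{[\rho]:\rho\in\mathcal N,\ h_2(\rho)\in V\},\qquad U_k=\{[\rho]\in U:h_1(\rho)\in O_k\}.$$

We claim that $h_1$ takes no value in $\partial O_k$ on $U$. Since $f$ is an open map, every point of $\partial O_k$ has the form $f(k-t_1^*-z)$ with $z\in\partial O$. Suppose that $[\rho]\in U$ and that $h_1(\rho)$ is such a point. By \eqref{eq:period}, the elements $\rho(\gamma_1)$ and $\rho(\gamma_2)$ have periods
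$$\tau_1=k-t_1^*-z,\qquad\tau_2=l-t_2^*-z',\qquad\text{where }|z'|<\varepsilon.$$
By \eqref{eq:key} with $n=(k,l)$, and by \eqref{eq:wall}, we get $\rho|_\Sigma\not\in\K$. But $\rho$ is discrete and faithful. The image of $\pi_1(\Sigma)$ in $G$ is torsion-free, and it is non-abelian because $\rho_*$ maps it to a group containing a thrice-punctured sphere group. So $\rho|_\Sigma\in\K$. This contradiction proves the claim. Hence $U_k$ is open and closed in $U$.

\medskip\noindent\textbf{Step 2} (Accumulation).
By \eqref{eq:inside}, we have $[\rho_{(k,l)}]\in U_k$ for all $k\ge l$. Along a subsequence, $\rho_{(k,l)}$ converges to some $\sigma\in\mathcal N_0$. Algebraic limits of non-elementary discrete faithful representations are discrete and faithful, so $[\sigma]\in\overline{\QC(G,S)}$. The last condition in \eqref{eq:inside} gives $h_2(\sigma)\in V$. Thus $[\sigma]\in U$.

The compact sets $\overline{O_k}$ tend to $0$ and do not contain it. After passing to a further subsequence, they are pairwise disjoint, and so are the $U_k$. Finally, $U_k$ is open and $[\rho_{(k,l)}]\in\overline{\QC(G,S)}$. So we can choose $\sigma_k\in U_k\cap\QC(G,S)$ with $\sigma_k\to[\sigma]$. Therefore $[\sigma]$ is a comb point. As $\mathcal N_0$ was arbitrary, the theorem follows.
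\end{proof}

\subsection{The acylindrical dichotomy}
The remaining half of Theorem \ref{thm:acy} is a combination of known theorems.

\begin{proof}[Proof of Theorem \ref{thm:acy}]
If some component has $\xi\ge2$, apply Theorem \ref{thm:main} with $X=\overline{\QC(G)}$. Otherwise let $S_1,\dots,S_r$ be the components with $\xi=1$. The others are thrice-punctured spheres, so $\QC(G)\cong(\Hyp^2)^r$.

A punctured torus group has a pair of end invariants $\nu=(\nu_+,\nu_-)$ in the closed disk $\overline{\Hyp^2}$. Minsky \cite{Min99} proved that $\nu$ is a bijection onto the complement of the diagonal of $\partial\Hyp^2\times\partial\Hyp^2$, and that $\nu^{-1}$ is continuous. The same holds for four-punctured sphere groups, which are naturally commensurable with punctured torus groups.

For $\rho\in\QC(G)$, the invariant $\nu_+(\rho|_{S_j})$ is the conformal structure on $S_j$, and $\nu_-(\rho|_{S_j})$ is the skinning surface. By the Bounded Image Theorem (see \cite{Ken10,BBCM20}), the latter stays in a compact set $C_j\subseteq\Hyp^2$.

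Suppose that $\rho_k\to\rho$ and $\nu_-(\rho_k|_{S_j})\in C_j$. Every accumulation point of $\nu(\rho_k|_{S_j})$ lies in $\overline{\Hyp^2}\times C_j$, where $\nu^{-1}$ is defined and continuous. So it equals $\nu(\rho|_{S_j})$. It follows first that $\nu_-(\rho|_{S_j})\in C_j$ on all of $\overline{\QC(G)}$, and then that
$$\Phi:\overline{\QC(G)}\longrightarrow\bigl(\overline{\Hyp^2}\bigr)^r,\qquad\Phi(\rho)=\bigl(\nu_+(\rho|_{S_j})\bigr)_j,$$
is continuous. Its domain is compact \cite{Thu86} and its image is dense, so it is surjective.

Let $\rho\in\overline{\QC(G)}$. By Johannson's theorem \cite{Joh79}, $\rho$ is induced by a homeomorphism between compact cores, taken relative to the cusps of $G$. The part of the manifold beyond $S_j$ lifts isometrically to the cover for $S_j$. Its end invariant is therefore $\nu_+(\rho|_{S_j})$ if the homeomorphism preserves orientation, and $\nu_-(\rho|_{S_j})$ if not. In the second case $\rho$ is geometrically finite with no new parabolics. Marden's stability theorem \cite{Mar74} then puts $\rho$ in $\QC(G)$, where the homeomorphism can be taken to preserve orientation.

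So $\Phi(\rho)$ always records the end invariants of $\rho$. By the Ending Lamination Theorem \cite{BCM12}, $\Phi$ is injective. Hence it is a homeomorphism.
\end{proof}

\begin{thebibliography}{BBCLM19}
\bibitem[AC96]{AC96} J. Anderson and R. Canary, \emph{Algebraic limits of Kleinian groups which rearrange the pages of a book}, Invent. Math. 126 (1996).
\bibitem[Ber70]{Ber70} L. Bers, \emph{On boundaries of Teichm\"uller spaces and on Kleinian groups I}, Ann. of Math. 91 (1970).
\bibitem[BO88]{BO88} F. Bonahon and J.-P. Otal, \emph{Vari\'et\'es hyperboliques \`a g\'eod\'esiques arbitrairement courtes}, Bull. London Math. Soc. 20 (1988).
\bibitem[BBCLM19]{BBCLM19} J. Brock, K. Bromberg, R. Canary, C. Lecuire and Y. Minsky, \emph{Local topology in deformation spaces of hyperbolic 3-manifolds II}, Groups Geom. Dyn. 13 (2019).
\bibitem[BBCM11]{BBCM11} J. Brock, K. Bromberg, R. Canary and Y. Minsky, \emph{Local topology in deformation spaces of hyperbolic 3-manifolds}, Geom. Topol. 15 (2011).
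\bibitem[BBCM20]{BBCM20} J. Brock, K. Bromberg, R. Canary and Y. Minsky, \emph{Windows, cores and skinning maps}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem[BCM12]{BCM12} J. Brock, R. Canary and Y. Minsky, \emph{The classification of Kleinian surface groups, II: The ending lamination conjecture}, Ann. of Math. 176 (2012).
\bibitem[Bro11]{Bro11} K. Bromberg, \emph{The space of Kleinian punctured torus groups is not locally connected}, Duke Math. J. 156 (2011).
\bibitem[BH01]{BH01} K. Bromberg and J. Holt, \emph{Self-bumping of deformation spaces of hyperbolic 3-manifolds}, J. Differential Geom. 57 (2001).
\bibitem[Can10]{Can10} R. Canary, \emph{Introductory bumponomics: the topology of deformation spaces of hyperbolic 3-manifolds}, in Teichm\"uller Theory and Moduli Problem, Ramanujan Math. Soc., 2010.
\bibitem[CCHS03]{CCHS03} R. Canary, M. Culler, S. Hersonsky and P. Shalen, \emph{Approximation by maximal cusps in boundaries of deformation spaces of Kleinian groups}, J. Differential Geom. 64 (2003).
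\bibitem[Com96]{Com96} T. Comar, \emph{Hyperbolic Dehn surgery and convergence of Kleinian groups}, Ph.D. thesis, University of Michigan, 1996.
\bibitem[FPS22]{FPS22} D. Futer, J. Purcell and S. Schleimer, \emph{Effective drilling and filling of tame hyperbolic 3-manifolds}, Comment. Math. Helv. 97 (2022).
\bibitem[Joh79]{Joh79} K. Johannson, \emph{Homotopy equivalences of 3-manifolds with boundaries}, Lecture Notes in Math. 761, Springer, 1979.
\bibitem[JK82]{JK82} T. J{\o}rgensen and P. Klein, \emph{Algebraic convergence of finitely generated Kleinian groups}, Quart. J. Math. Oxford 33 (1982).
\bibitem[KS93]{KS93} L. Keen and C. Series, \emph{Pleating coordinates for the Maskit embedding of the Teichm\"uller space of punctured tori}, Topology 32 (1993).
\bibitem[Ken10]{Ken10} A. Kent, \emph{Skinning maps}, Duke Math. J. 151 (2010).
\bibitem[KT90]{KT90} S. Kerckhoff and W. Thurston, \emph{Non-continuity of the action of the modular group at Bers' boundary of Teichm\"uller space}, Invent. Math. 100 (1990).
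\bibitem[Kra90]{Kra90} I. Kra, \emph{Horocyclic coordinates for Riemann surfaces and moduli spaces I}, J. Amer. Math. Soc. 3 (1990).
\bibitem[Lav89]{Lav89} P. Lavaurs, \emph{Syst\`emes dynamiques holomorphes: explosion de points p\'eriodiques paraboliques}, thesis, Universit\'e Paris-Sud, 1989.
\bibitem[LLM22]{LLM22} R. Lodge, Y. Luo and S. Mukherjee, \emph{Circle packings, kissing reflection groups and critically fixed anti-rational maps}, Forum Math. Sigma 10 (2022).
\bibitem[LZ24]{LZ24} Y. Luo and Y. Zhang, \emph{Disk patterns, quasi-duality and the uniform bounded diameter conjecture}, arXiv:2408.10344.
\bibitem[Mag09]{Mag09} A. Magid, \emph{Examples of relative deformation spaces that are not locally connected}, Math. Ann. 344 (2009).
\bibitem[Mag12]{Mag12} A. Magid, \emph{Deformation spaces of Kleinian surface groups are not locally connected}, Geom. Topol. 16 (2012).
\bibitem[Mar74]{Mar74} A. Marden, \emph{The geometry of finitely generated Kleinian groups}, Ann. of Math. 99 (1974).
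\bibitem[McM91]{McM91} C. McMullen, \emph{Cusps are dense}, Ann. of Math. 133 (1991).
\bibitem[McM98]{McM98} C. McMullen, \emph{Complex earthquakes and Teichm\"uller theory}, J. Amer. Math. Soc. 11 (1998).
\bibitem[Min99]{Min99} Y. Minsky, \emph{The classification of punctured-torus groups}, Ann. of Math. 149 (1999).
\bibitem[Miy03]{Miy03} H. Miyachi, \emph{Cusps in complex boundaries of one-dimensional Teichm\"uller spaces}, Conform. Geom. Dyn. 7 (2003).
\bibitem[Mor84]{Mor84} J. Morgan, \emph{On Thurston's uniformization theorem for three-dimensional manifolds}, in The Smith Conjecture, Academic Press, 1984.
\bibitem[Thu86]{Thu86} W. Thurston, \emph{Hyperbolic structures on 3-manifolds I: Deformation of acylindrical manifolds}, Ann. of Math. 124 (1986).
\end{thebibliography}

\end{document}
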